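\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsfonts,amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\stm}[1]{\par\vspace{0.3cm}\noindent\textbf{#1.}\ }
\newcommand{\prf}{\par\vspace{0.3cm}\noindent\textit{Proof:}\ }
\newcommand{\fin}{\hfill$\square$\par\vspace{0.3cm}}
\numberwithin{equation}{section}

\begin{document}

\title[The frozen phase on nonamenable groups]{Exact asymptotics of the frozen phase of directed polymers on nonamenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\subsection*{Abstract}

We study the directed polymer in a Gaussian space-time environment on a nonamenable Cayley graph. Its paths can separate and meet again, so there is no branching property and no KPP recursion. We prove that it nevertheless has the low temperature behavior of the Derrida--Spohn model. The free energy has Bramson's $\frac32$ logarithmic correction, and the normalized partition function converges in law to a mixture of stable laws. The point-to-point partition functions freeze onto a single wave with tail $xe^{-\theta x}$. On every nonamenable Cayley graph this holds in an interval of temperatures below the critical one. On a suitable Cayley graph of every finitely generated nonamenable group it holds at all temperatures below the critical one.

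\section{Introduction}

In the model of Derrida and Spohn \cite{DS}, a polymer descends a $K$-ary tree whose bonds carry independent Gaussian potentials. Two paths that have separated never meet again, and so the Laplace transform of the partition function solves a closed recursion of KPP type. Webb \cite{Webb} analyzed this recursion with the methods of Bramson \cite{Bramson}. He showed that for inverse temperatures $\beta>\sqrt{2\log K}$ the solution approaches a wave that does not depend on $\beta$. The position of the wave has a logarithmic correction with the factor $\frac32$, and its tail has the form $xe^{-cx}$. Carpentier and Le Doussal \cite{CLD} argued that such freezing is universal, and Webb asks for a description of the universality class.

Much has been added to this class since. The corresponding results are known for general branching random walks \cite{HS,Aidekon,Madaule} and for logarithmically correlated Gaussian fields \cite{DRZ,MRV}. The logarithmic correction is also known for branching products of random matrices \cite{GMX}. In all these models, trajectories that have separated stay independent, at least approximately. This fails for the model that the tree was meant to approximate: a random walk on a graph, weighted by a space-time potential. It fails even if the graph is itself a tree, since the walk can step back. Polymers on general graphs were studied by Cosco, Seroussi and Zeitouni \cite{CSZ}, who give criteria for weak and strong disorder. We know of no earlier result on the logarithmic correction or the limit law in their low temperature phase on nonamenable Cayley graphs. Our goal is to place these polymers in the Derrida--Spohn class, with no geometric assumption such as hyperbolicity.

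Let $\Gamma$ be a countable group with identity $e$. Let $\nu$ be a finitely supported probability measure on $\Gamma$, with convolution powers $\nu_n$. We assume that
\begin{equation}\label{rho}
\rho=\limsup_{n\to\infty}\big(\max_y\nu_n(y)\big)^{1/n}<1 .
\end{equation}
For symmetric $\nu$, $\rho$ is the norm of convolution by $\nu$ on $\ell^2(\Gamma)$. By Kesten's theorem \cite{Kesten}, \eqref{rho} holds for simple random walk on every nonamenable Cayley graph. Let $\omega(t,y)$, $t\ge1$, $y\in\Gamma$, be independent standard Gaussians, and put
\[
W_n(y)=\sum_{\pi:\ \pi_0=e,\ \pi_n=y}\ \prod_{t=1}^n\nu(\pi_{t-1}^{-1}\pi_t)\,e^{\beta\omega(t,\pi_t)-\beta^2/2},\qquad W_n=\sum_yW_n(y).
\]
The free energy is $f(\beta)=\lim n^{-1}\E\log W_n$, and the critical point is $\beta_c=\sup\{\beta:f(\beta)=0\}$. As in the work of Comets and Vargas \cite{CV} on $\Z^d$, consider
\begin{equation}\label{phi}
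\phi(q)=\lim_{n\to\infty}\frac1n\log\sum_y\E W_n(y)^q\quad(0<q\le1),\qquad v=\inf_{0<q\le1}\frac{\phi(q)}q .
\end{equation}
The sums are submultiplicative in $n$, so the limit exists and is an infimum. The function $\phi$ is convex. We compare it with the best free energy available to a polymer whose endpoint is prescribed,
\begin{equation}\label{v0}
v_0=\limsup_{n\to\infty}\frac1n\max_y\E\log W_n(y)\le\log\rho .
\end{equation}
We say that the \emph{gap condition} holds at $\beta$ if there is a $\theta\in(0,1)$ with
\begin{equation}\label{gap}
\phi(\theta)=\theta v\qquad\text{and}\qquad\phi'(\theta-)>v_0 .
\end{equation}

We shall prove that for every $\nu$ satisfying \eqref{rho}, $0<\beta_c<\infty$ and the gap condition holds on a nonempty interval $(\beta_c,\beta_1)$ (Theorem 7.2). We shall also prove that it holds for all $\beta>\beta_c$ on some Cayley graph of every finitely generated nonamenable group, and on all regular trees of large degree (Corollary 7.4). We do not prove it at all low temperatures on all nonamenable Cayley graphs.

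Our main result (Theorem 6.5) gives the exact asymptotics whenever \eqref{gap} holds. The centering is
\begin{equation}\label{centering}
m^\beta(n)=vn-\frac3{2\theta}\log n .
\end{equation}
There are a function $D$ of the environment, with $0<D<\infty$ almost surely, and a constant $x_1$ such that
\begin{equation}\label{stable}
e^{-m^\beta(n)}W_n\ \longrightarrow\ e^{x_1}D^{1/\theta}\,\mathcal S
\end{equation}
in law, jointly with $\omega$. Here $\mathcal S$ is independent of $\omega$ and $\E e^{-s\mathcal S}=e^{-s^\theta}$. To see freezing, regard the numbers $-\log W_n(y)$ as the energies of a random energy model at inverse temperature $\gamma$, with generating functions
\[
G_n^\gamma(x)=\E\exp\Big(-e^{-\gamma x}\sum_yW_n(y)^\gamma\Big),\qquad G_n^\infty(x)=\PP\big(\max_y\log W_n(y)\le x\big).
\]
For every $\gamma\in(\theta,\infty]$ there is a constant $x_\gamma$ such that, uniformly in $x$,
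\begin{equation}\label{freeze}
G_n^\gamma\big(x+m^\beta(n)+x_\gamma\big)\ \longrightarrow\ w(x)=\E\exp\big(-e^{-\theta x}D\big).
\end{equation}
Thus neither the wave nor the logarithmic correction depends on $\gamma$. Finally,
\begin{equation}\label{tail}
\lim_{x\to\infty}\frac{e^{\theta x}}x\big(1-w(x)\big)=1 .
\end{equation}
If $\nu$ is uniform on $K$ free generators, without their inverses, the model is that of Derrida and Spohn. Then $\sum_yW_n(y)^\gamma$ is a multiple of its partition function at inverse temperature $\gamma\beta$, and \eqref{freeze} is the known freezing on the tree.

In place of the recursion we work with a distinguished path, the spine, in the size-biased environment; for polymers this construction goes back to Birkner \cite{Birkner}. The gap condition makes long excursions away from the spine exponentially unlikely, much like the mass gap in Ornstein--Zernike theory \cite{CIV}. We deduce in Sections 2 and 3 that, under a suitable tilt, the point-to-point free energy along the spine is close to a Brownian motion. Section 4 turns this into ballot estimates, using the idea of Denisov and Wachtel \cite{DW} of applying a strong approximation on successive scales (see also \cite{GLP}). Section 5 gives the upper bound by a barrier argument of the kind used in \cite{Bramson,Aidekon}. In Section 6 we show that the cluster at the tip of the spine decouples from the rest of the partition function. This yields an ordinary differential equation for the conditional Laplace transform, which we solve. Section 7 verifies the gap condition.

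\section{Tools: a spine and its excursions}

In Sections 2--6 we fix $\beta$ and $\theta$ as in \eqref{gap}. The positive constants $c,C$ may change from line to line. We multiply every site weight by $e^{-v}$ and write $Z(i,x;j,y)$ for the resulting partition function of paths from $(i,x)$ to $(j,y)$. It includes the weight of the last site but not of the first. Thus $Z_n(y)=e^{-vn}W_n(y)$ and $Z_n=e^{-vn}W_n$. Put
\[
a_n(q)=\sum_y\E Z_n(y)^q,\qquad a_n=a_n(\theta).
\]
By \eqref{phi} and \eqref{gap}, $a_n(q)\ge1$ for all $q\in(0,1]$, and $a_n=e^{o(n)}$.

Since $\theta$ minimizes $\phi(q)-qv$, we have $\phi'(\theta-)\le v$. Fix $u<0$ with $v_0<u+v<\phi'(\theta-)$. For a small $\delta\in(0,\theta)$, fixed from now on,
\begin{equation}\label{two}
a_n(\theta-\delta)\le Ce^{-\delta un-cn},\qquad\max_y\E Z_n(y)^\delta\le Ce^{\delta un-cn}.
\end{equation}
The first bound follows from the definition of the left derivative. For the second, $\log Z_n(y)$ is a $\beta\sqrt n$-Lipschitz function of $\omega$, so Gaussian concentration gives $\log\E Z_n(y)^\delta\le\delta\,\E\log Z_n(y)+\delta^2\beta^2n/2$.

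Let $S_t=s_1\cdots s_t$ be the random walk with step law $\nu$, called the spine. Given $S$, add $\beta$ to the variables $\omega(t,S_t)$. Let $\bP_n$ be $e^{-vn}$ times the joint law of the spine and this environment up to time $n$. If $Z(\pi)$ is the contribution of a path $\pi$ to $Z_n$, then for $F\ge0$
\begin{equation}\label{spine}
\E\sum_\pi Z(\pi)F(\pi,\omega)=\bP_n[F(S,\omega)].
\end{equation}
In the coordinates $\eta_t=(s_t,(\omega(t,S_ty))_{y\in\Gamma})$, the measure $\bP_n$ is a product of identical factors.

The following are functions of $\eta_{i+1},\dots,\eta_j$. Let $Z_{i,j}=Z(i,S_i;j,S_j)$ and $V_{i,j}=\log Z_{i,j}$; we write $V_j=V_{0,j}$. Let $E_{i,j}$ be the contribution to $Z_{i,j}$ of the \emph{excursions}, that is, the paths avoiding the spine strictly between times $i$ and $j$. Let $E^\circ_{i,j}$ be $E_{i,j}$ with the weight of its last site removed. Further, let $Y_i(y)$ be the partition function of paths from $(i,S_i)$ to $(n,y)$ that avoid the spine after time $i$, and put $Y_i=\sum_yY_i(y)$. Then
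\begin{equation}\label{last}
Z_n(y)=\sum_{i=0}^ne^{V_i}Y_i(y).
\end{equation}

Write $\E^\circ$ for integration over the variables off the spine. If $F\ge0$ is decreasing and $F'\ge0$ is increasing in these variables, Harris' inequality gives
\begin{equation}\label{harris}
\bP_n[FF']\le\bP_n[F\,\E^\circ F'].
\end{equation}
Given $S$, the quantities $E^\circ_{i,j}$ and $Y_i$ use only these variables. They are therefore dominated by unrestricted partition functions in a centered environment. In particular
\begin{equation}\label{off}
\E^\circ(E^\circ_{i,j})^\delta\le Ce^{(\delta u-c)(j-i)},\qquad\E^\circ Y_i^q\le\E Z_{n-i}^q .
\end{equation}

For $0\le i<t<j\le n$ put
\[
R_{i,t,j}=\frac{E_{i,j}}{Z_{i,t}Z_{t,j}},\qquad\Delta_t=\sum_{i,j:\ i<t<j}R_{i,t,j}.
\]

\stm{Lemma 2.1} For $a\le t\le b$ we have $Z_{a,t}Z_{t,b}\le Z_{a,b}\le(1+\Delta_t)Z_{a,t}Z_{t,b}$. A path sampled from $Z_{a,b}$ makes an excursion from $i<t$ to $j>t$ with probability at most $R_{i,t,j}$.

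\prf The paths through $(t,S_t)$ contribute $Z_{a,t}Z_{t,b}$. Those making the excursion contribute $Z_{a,i}E_{i,j}Z_{j,b}\le R_{i,t,j}Z_{a,t}Z_{t,b}$. \fin

The tilt that we need is
\[
\Pi_n=Z_{0,n}^{\theta-1}\,\bP_n,\qquad Q_n=\Pi_n/a_n .
\]
By \eqref{spine}, $\Pi_n[e^{sV_n}]=a_n(\theta+s)$, so $Q_n$ is a probability measure. For a partition $\mathcal P$ of $(0,n]$ into $|\mathcal P|$ intervals, let
\[
\Pi_{\mathcal P}=\prod_{(i,j]\in\mathcal P}Z_{i,j}^{\theta-1}\ \bP_n=\bigotimes_{(i,j]\in\mathcal P}\Pi_{j-i}.
\]
By Lemma 2.1, refining the partition increases this measure.

\stm{Lemma 2.2} We have $a_n\le C$. Moreover,
\[
\Pi_{\mathcal P}[R_{i,t,j}^\delta]\le C^{|\mathcal P|}e^{-c(j-i)},\qquad Q_n\big(Z_{i,j}<e^{u(j-i)}\big)\le Ce^{-c(j-i)},\qquad Q_n[Y_i^\theta]\le C .
\]

\prf Following the spine in the last step shows that $R_{i,t,j}\le CE^\circ_{i,j}/(Z_{i,t}Z_{t,j-1})$. Refine $\mathcal P$ at $i$, $t$ and $j-1$. Bound the denominator from below by the product of the partition functions of the intervals of the refinement inside $(i,j-1]$. Then \eqref{harris}, \eqref{off} and \eqref{two} give
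\begin{equation}\label{pre}
\Pi_{\mathcal P}[R_{i,t,j}^\delta]\le C^{|\mathcal P|}e^{-c(j-i)}\prod_Ia_{|I|},
\end{equation}
where $I$ runs over the remaining intervals.

Let $A_n=\max_{k\le n}a_k$, and suppose that $a_n=A_n$. Apply \eqref{pre} to the two halves of $(0,2n]$, with $t=n$. The product is at most $a_n^2$, so $(Q_n\otimes Q_n)[\Delta_n^\delta]\le C$. By Lemma 2.1,
\[
a_{2n}\ge a_n^2\,(Q_n\otimes Q_n)\big[(1+\Delta_n)^{\theta-1}\big]\ge ca_n^2 .
\]
It follows that $cA_{2n}\ge(cA_n)^2$ for every $n$. Since $A_n=e^{o(n)}$, iteration forces $cA_n\le1$.

The first estimate now follows from \eqref{pre}. For the second, cut at $i$ and $j$ to get $\Pi_n[Z_{i,j}^{-\delta}]\le Ca_{j-i}(\theta-\delta)$, and use \eqref{two}. The third follows from \eqref{harris}, \eqref{off} and $\E Z_k^\theta\le a_k$. \fin

\section{The free energy along the spine}

Under $Q_n$ the increments of $V$ are neither independent nor Markov. In this section we show that they behave as if they were independent. The first two lemmas rest on exchanging the tails of two objects, first two paths and then two environments.

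\stm{Lemma 3.1} Let $(i,j]\subset(0,n]$ have length $L$. Outside a set of $\Pi_{\mathcal P}$-measure at most $C^{|\mathcal P|}e^{-c\sqrt L}$, we have
\[
|V_{a,b}+V_{a',b'}-V_{a,b'}-V_{a',b}|\le Ce^{-c\sqrt L}\qquad\text{for all }a,a'\le i,\ \ b,b'\ge j .
\]

\prf We may assume that $L$ is large. Let $\ell=\lfloor\sqrt L\rfloor$. Place $r=\lfloor L/2\ell\rfloor$ consecutive windows of length $2\ell$ in $(i,j]$, with midpoints $t_1,\dots,t_r$. Write $\Delta_{t_k}=\Delta_k'+\Delta_k''$, where $\Delta_k'$ collects the excursions of length at most $\ell$. By Lemma 2.2, $\sum_k\Delta_k''\le e^{-c\ell}$ outside a set of the permitted measure.

The variable $\Delta_k'$ depends only on the $k$th window. Refining $\mathcal P$ at the ends of the windows and using Lemma 2.2, the set where at least $r/2$ of the $\Delta_k'$ exceed $M$ has measure at most $C^{|\mathcal P|+r}M^{-\delta r/2}$. For a large constant $M$ this is also permitted.

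Fix an environment outside these two sets. Sample two independent paths between points of the spine, each starting by time $i$ and ending at time $j$ or later. Reveal each path up to its first contact with the spine at or after $t_{k-1}$; for $k=1$ reveal nothing. Unless one of them has made an excursion over both $t_{k-1}$ and $t_k$, Lemma 2.1 shows that both visit $(t_k,S_{t_k})$ with conditional probability at least $(1+\Delta_{t_k})^{-2}$. Hence they share none of these points with probability at most
\[
\big(1-(M+2)^{-2}\big)^{r/2}+2\sum_k\Delta''_k\le Ce^{-c\sqrt L}.
\]
Exchanging the two paths after their first shared point of this kind preserves the product of their weights. So the pairs that share a point contribute equally to $Z_{a,b}Z_{a',b'}$ and to $Z_{a,b'}Z_{a',b}$, which proves the claim. \fin

\stm{Lemma 3.2} Let $\ell\ge1$. For $i,j\ge0$ let $\Pi^{i,j}$ be the image of $\Pi_{i+\ell+j}$ under deletion of $\eta_{i+1},\dots,\eta_{i+\ell}$. In total variation,
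\[
\big\|a_\ell\,\Pi^{i,j}-\Pi^{i,0}\otimes\Pi^{0,j}\big\|\le\epsilon_\ell:=Ce^{-c\ell^{1/5}} .
\]

\prf Split the deleted interval into $N=\lceil\ell^{1/5}\rceil$ blocks of nearly equal length. Let $y_1,\dots,y_N$ be the configurations in these blocks, and let $y_0,y_{N+1}$ be the two outer configurations. All integrals are taken with respect to the corresponding measures $\Pi$. For configurations $y,y'$ on adjacent intervals $(a,t]$ and $(t,b]$, put
\[
\kappa(y,y')=\big(Z_{a,t}Z_{t,b}/Z_{a,b}\big)^{1-\theta}\in(0,1].
\]
The density of $\Pi_{i+\ell+j}$ with respect to the product measure is at most one. Apply Lemma 3.1 to each block and telescope. This shows that the density differs from $\prod_{k=0}^N\kappa(y_k,y_{k+1})$ by at most $C^Ne^{-c\ell^{2/5}}$ in $L^1$. The same holds when an outer configuration is absent, with the corresponding factor omitted.

Up to an error $\epsilon_\ell$, the signed measure in the statement therefore has density
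\[
\int\kappa(y_0,y_1)\prod_{k=1}^{N-1}\kappa_k\ \big(\kappa(y_N,y_{N+1})-\kappa(y_N',y_{N+1})\big)\,dy\,dy',
\]
where $\kappa_k=\kappa(y_k,y_{k+1})\kappa(y_k',y_{k+1}')$ and we integrate over two copies of the inner blocks. Write $\kappa_k=\kappa_k^s+\kappa_k^r$ with
\[
\kappa_k^s=\min\{\kappa_k,\ \kappa(y_k,y'_{k+1})\kappa(y_k',y_{k+1})\}.
\]
Expand the product according to the first index $k$ at which $\kappa^s_k$ is chosen. The term $\kappa_1^r\cdots\kappa_{k-1}^r\kappa_k^s\kappa_{k+1}\cdots\kappa_{N-1}$ is invariant under exchanging $y_l$ and $y_l'$ for all $k<l\le N$, while the last factor of the integrand changes sign. These terms vanish, and it remains to bound $\int\prod_k\kappa_k^r$.

Call $k$ good if $\kappa(y_k,y'_{k+1})$ and $\kappa(y'_k,y_{k+1})$ are both at least $\varepsilon$. Then $\kappa^r_k\le(1-\varepsilon^2)\kappa_k$. Since $\int\prod_k\kappa_k\le(a_\ell+\epsilon_\ell)^2\le C$, the set where at least half of the indices are good contributes at most $C(1-\varepsilon^2)^{N/2}$. Elsewhere there are at least $(N-1)/4$ bad indices of the same parity, and these involve disjoint variables. By Lemmas 2.1 and 2.2, $\{\kappa<\varepsilon\}$ has measure at most $C\varepsilon^\delta$. This part therefore contributes at most $C^N\varepsilon^{\delta(N-1)/4}$. Take $\varepsilon$ to be a small constant. \fin

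Comparing total masses with $j=1$ gives $a_{n+1}/a_n=a_{\ell+1}/a_\ell+O(\epsilon_\ell)$ for $n\ge\ell$. These ratios converge, and their limit is one because $1\le a_n\le C$. Thus $a_{\ell+1}/a_\ell=1+O(\epsilon_\ell)$, and $a_n$ has a limit $a_\infty\ge1$.

Lemma 3.2 also shows that the coordinates on the two sides of a gap of length $\ell$ are independent under $Q_n$, up to $C\epsilon_\ell$ in total variation. With the same error, the law of one side does not depend on the length of the other. Consequently $Q_n$ has three limits:
\begin{itemize}
\item a law $Q^+$ for $(\eta_t)_{t\ge1}$, seen from the beginning;
\item a law $Q^-$ for $(\eta_t)_{t\le0}$, seen from the end;
\item a stationary law $Q^0$ for $(\eta_t)_{t\in\Z}$, seen from the bulk.
\end{itemize}
Each approximates $Q_n$ within $C\epsilon_\ell$ on the coordinates at distance at least $\ell$ from the ends that are sent to infinity.

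Let $X_t=V_t-V_{t-1}$ and $X_t^\ell=V_{t-\ell,t}-V_{t-\ell,t-1}$. By Lemma 2.1, $0\le X_t^\ell-V_{t-1,t}\le\log(1+\Delta_{t-1})$. The law of $\eta_t$ under $Q_n$ is at most $C\Pi_1$. Hence $X_t$, $X^\ell_t$ and $\omega(t,S_t)$ have uniform exponential tails. By Lemma 3.1,
\begin{equation}\label{local}
\sup_{\ell'\ge\ell}|X_t^{\ell'}-X_t^\ell|\le Ce^{-c\sqrt\ell}\quad\text{with probability at least }1-Ce^{-c\sqrt\ell}.
\end{equation}
These bounds pass to the three limits. Under $Q^0$ and $Q^-$ we define $X_t=\lim_\ell X_t^\ell$.

We call a quantity \emph{negligible} if it is $O(n^{-A})$ for every $A$, and an event negligible if its probability is. From now on $\ell=\lceil\log^6n\rceil$, so that $\epsilon_\ell$ and the errors in \eqref{local} are negligible.

Local estimates require some smoothness. For this we use the coordinates
\[
\zeta_t=\big(s_t,(\omega(t,S_ty))_{y\ne e},X_t\big).
\]
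Let $J$ be the set of integers in $(n/3,2n/3]$. Let $T_r$ add $r/|J|$ to $X_t$ for each $t\in J$, and leave everything else in $\zeta$ unchanged.

\stm{Lemma 3.3} Uniformly in $0\le F\le1$ and $|r|\le n^{0.45}$, we have $Q_n[F]=(1+o(1))Q_n[F\circ T_r]$ up to a negligible error.

\prf Write $\omega_t=\omega(t,S_t)$. Decomposing $Z_{0,t}$ at the last contact before $t$ gives
\[
\beta\omega_t-\beta^2/2-v=-\log\sum_{i<t}e^{V_i-V_t}E^\circ_{i,t}.
\]
Given the steps and the variables off the spine, $(X_t)\mapsto(\omega_t)$ is thus a triangular bijection with constant Jacobian. The conditional density of $(X_t)$ is proportional to
\[
\varphi=\exp\Big(-(1-\theta)V_n-\frac12\sum_t(\omega_t-\beta)^2\Big).
\]
With $h=r/|J|$, the map $T_r$ adds $-\log\sum_iq_{i,t}e^{-h|J\cap(i,t]|}$ to $\beta\omega_t$. Here $q_{i,t}=Z_{0,i}E_{i,t}/Z_{0,t}$ is a probability vector in $i$. By Lemmas 2.1 and 2.2, outside a negligible event we have $q_{i,t}\le e^{-c(t-i)}$ whenever $t-i\ge\ell$, and $|\omega_t|\le\ell$ for all $t$. There, Taylor's formula gives
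\[
\log(\varphi\circ T_r/\varphi)=hH+O(h^2n\ell^3)\qquad\text{for }|h|\le n^{-1/2},
\]
with a random variable $H$ that does not depend on $h$.

Since $Q_n[\varphi\circ T_r/\varphi]=1$, the left side exceeds $\ell$ with negligible probability. Taking $h=\pm n^{-1/2}$ shows that $|H|\le C\sqrt n\,\ell^3$ outside a negligible event. Off these events $\varphi\circ T_r/\varphi=1+o(1)$ for $|r|\le n^{0.45}$. The identity $Q_n[F]=Q_n[(F\circ T_r)\,\varphi\circ T_r/\varphi]$ now gives the lower bound for $Q_n[F]$. Applying that bound to $F\circ T_r$ and $-r$ gives the upper one. \fin

\stm{Lemma 3.4} There is a $\sigma>0$ with the following property. For $0\le i<j\le n$, an extension of $Q_n$ carries a Brownian motion $B$, independent of $(\eta_t)_{t\notin(i,j]}$, such that outside a negligible event
\[
\max_{i\le t\le j}|V_t-V_i-\sigma B_{t-i}|\le n^{0.41}.
\]

\prf By \eqref{local} and Lemma 3.2, the covariances of $(X_t)$ under $Q^0$ decay faster than any power. Let $\bar x$ be the mean of $X_0$ and let $\sigma^2=\sum_{t\in\Z}\mathrm{Cov}(X_0,X_t)\ge0$. We first prove the assertion for $V_t-\bar xt$.

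Replace $X_t$ by $X_t^\ell$, and discard $2\ell$ increments at each end of $(i,j]$. Divide the rest into alternating long and short blocks, of lengths $\lceil n^{1/5}\rceil$ and $2\ell$. Outside a negligible event, the discarded increments and any incomplete block contribute $O(n^{1/5}\ell)$. The sums over the long blocks depend on coordinates separated by gaps of length $\ell$ from each other and from the outer coordinates. Outside a negligible event they therefore agree with i.i.d.\ variables, distributed as under $Q^0$ and independent of the outer coordinates. The same holds, separately, for the short blocks. By Doob's and Rosenthal's inequalities, the centered i.i.d.\ sums for the short blocks have maximum $O(n^{0.4}\ell)$ in every $L^p$.

A centered long sum has variance $\sigma^2\lceil n^{1/5}\rceil+O(1)$ and is $O(n^{1/5})$ in every $L^p$. Skorokhod's embedding \cite[Appendix I]{HH} represents i.i.d.\ centered variables $Y$ as increments of a Brownian motion over i.i.d.\ times $\tau$, with $\E\tau=\E Y^2$ and $\E\tau^p\le C_p\E|Y|^{2p}$. Here the partial sums of these times differ from $\sigma^2$ times the elapsed time by at most $O(n^{0.8}\ell)$ in every $L^p$. The modulus of continuity of Brownian motion gives the required bound.

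In particular $V_n/n\to\bar x$ in probability. For fixed $s\in\R$ and large $n$,
\[
Q_n[e^{sV_n/n}]=a_n(\theta+s/n)/a_n\ge c,
\]
with $c$ independent of $s$. For each $s$ the left side is bounded in $n$, by H\"older's inequality and $a_n(q)\le a_1(q)^n$. Hence $e^{s\bar x}\ge c$ for all $s$, and $\bar x=0$. Finally, if $\sigma=0$, then $|V_n|\le n^{0.41}$ with probability tending to one. This contradicts Lemma 3.3 with $r=n^{0.45}$. \fin

\section{Ballot estimates}

We treat the two ends of the spine together. In the \emph{forward} case, $Q=Q^+$, $U_j=X_1+\dots+X_j$, and the first $m$ coordinates are $\zeta_1,\dots,\zeta_m$. In the \emph{backward} case, $Q=Q^-$, $U_j=-(X_0+\dots+X_{-j+1})$, and the first $m$ coordinates are $\zeta_0,\dots,\zeta_{-m+1}$.

A \emph{barrier at level} $x\ge0$ is a nonincreasing sequence $(\Xi_m)_{m\ge m_0}$, with $m_0\ge x$, such that:
\begin{itemize}
\item $\Xi_m$ is a $[0,1]$-valued function of the first $m$ coordinates;
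\item in the backward case, $\Xi_m$ is $C$-Lipschitz in $(U_j)_{j\le m}$ for the supremum norm;
\item for $m_0\le m<m'\le m^2$ and every $A$, with $U^*=\max_{m<j\le m'}U_j$,
\end{itemize}
\begin{equation}\label{barrier}
Q\big[\Xi_m-\Xi_{m'};\,U^*\le x-m^{1/3}\big]+Q\big[\Xi_{m'};\,U^*>x+m^{1/3}\big]\le C_Am^{-A}.
\end{equation}
All estimates below are uniform over barriers with the same constants $C,C_A$. We always take $m_0$ larger than a threshold depending on these constants. Put
\[
p_m=Q[\Xi_m],\qquad h_m=Q[\Xi_m(x-U_m)_+],\qquad H=h_{m_0}+m_0^{0.42}.
\]

\stm{Lemma 4.1} The limit $h(\Xi)=\lim h_m$ exists, and $|h(\Xi)-h_{m_0}|\le C(m_0^{0.42}+Hm_0^{-0.08})$. For $m\ge m_0^2$,
\[
p_m\le CHm^{-1/2},\qquad|h(\Xi)-h_m|\le CHm^{-0.08}.
\]

\prf Let $m<m'\le m^{1.02}$ and $d=m^{0.42}$. We use the results of Section 3 with $n=4m'$. By \eqref{local}, $\Xi_m$ and $U_m$ are, up to negligible errors, functions of the first $m+\ell$ variables $\eta_t$. By Lemma 3.4, $(U_{m+j}-U_m)_{j\le m'-m}$ is within $o(d)$ of $\sigma B_j$, where $B$ is independent of those variables.

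With $y=x-U_m$, condition \eqref{barrier} shows that, up to negligible errors, $\Xi_{m'}$ lies between the two variables
\[
\Xi_m\one\Big\{\max_{t\le m'-m}\sigma B_t\le y\mp d\Big\}.
\]
A Brownian motion started at $b>0$ and stopped at zero has mean $b$, and it survives until time $t$ with probability at most $Cb/\sqrt t$. Therefore
\begin{equation}\label{step}
|h_{m'}-h_m|\le dp_m+m^{-1},\qquad p_{m'}\le\frac{C(h_m+dp_m+1)}{\sqrt{m'-m}}.
\end{equation}
Set $m_{i+1}=\lfloor m_i^{1.02}\rfloor\ge2m_i$ and $H_i=h_{m_i}+m_i^{0.42}p_{m_i}+1$. Then \eqref{step} gives $H_{i+1}\le(1+Cm_i^{-0.08})H_i$, so $H_i\le CH$. The bound on $p_m$ follows from \eqref{step} when $2m_i\le m\le m_{i+1}$, and by monotonicity otherwise. Summing the first inequality in \eqref{step} along such a sequence, started at $m_0$ or at $m$, proves the other claims. \fin

Let $\alpha=1/10$. Our basic examples are
\[
\Xi^x_m=\exp\Big(-\sum_{j=0}^me^{U_j-x-2j^\alpha}\Big),\qquad A^x_m=\one\{U_j\le x-j^\alpha\text{ for }0\le j\le m\}
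\]
in the forward case, and the backward version $\hat\Xi^x$ of $\Xi^x$. For $x\ge1$ these are barriers at level $x$, with constants independent of $x$. For large $x$ take $m_0=\lceil x^{1.9}\rceil$. By Lemma 3.4, $\max_{j\le m_0}|U_j|\le x^{0.97}$ except with probability smaller than any power of $1/x$. So $h_{m_0}\sim x$, $H\le Cx$, and Lemma 4.1 gives
\begin{equation}\label{linear}
h(\Xi^x)\sim h(\hat\Xi^x)\sim h(A^x)\sim x\qquad(x\to\infty).
\end{equation}
For fixed $x$, these examples are also barriers at level zero. The choice of level does not affect $h$, since $p_m\to0$.

From now on we put
\[
\lambda_n=\frac3{2\theta}\log n,\quad\xi=V_n+\lambda_n,\quad m=\lfloor n^{0.99}\rfloor,\quad I(b)=\one\Big\{\max_{m<j<n-m}V_j\le b\Big\},
\]
with $\lambda_0=0$. Under $Q_n$, a backward barrier is evaluated at $\zeta_n,\dots,\zeta_{n-m+1}$, so that $U_j=V_{n-j}-V_n$.

\stm{Lemma 4.2} Let $\Xi$ be a forward barrier, and let $\hat\Xi(r)$, $r\in[r_0,r_0+1]$, be a measurable family of backward barriers with common constants. Suppose that $|b|$, $|r_0|$ and all levels are at most $2n^{1/3}$, and that $m_0\le n^{0.4}$ and $H\le\bar H$ for all these barriers. Then, uniformly,
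\begin{multline*}
n^{3/2}Q_n\big[\Xi_m\,I(b)\,\hat\Xi_m(\xi);\ \xi\in[r_0,r_0+1]\big]\\
=\frac{\sqrt{2/\pi}}{\sigma^3}\,h(\Xi)\int_{r_0}^{r_0+1}h(\hat\Xi(r))\,dr+o(\bar H^2).
\end{multline*}

\prf Let $d=n^{0.42}$. The map $T_s$ fixes the first and last $m$ coordinates $\zeta_t$, adds $s$ to $\xi$, and changes each $V_j$ by at most $|s|$. Average Lemma 3.3 over $|s|\le d$. Up to factors $1+o(1)$ and negligible terms, the expectation lies between the two quantities
\[
\frac1{2d}\int_{r_0}^{r_0+1}Q_n\big[\Xi_m\,I(b\mp d)\,\hat\Xi_m(r);\ |\xi-r|\le d\big]\,dr .
\]
Put $y=-V_m$ and $y'=V_n-V_{n-m}$. By \eqref{local}, we may treat $y'$ and $\hat\Xi_m(r)$ as functions of the last $m+\ell$ variables $\eta_t$. By Lemma 3.4, we may assume $|y|,|y'|\le n^{0.499}$.

Apply Lemma 3.4 on $(m,n-m-\ell]$; its error is $o(d)$. At a time $t\sim n$, the transition density of $\sigma B$ killed at zero, between points $y_1,y_2\in(0,2n^{0.499}]$, is
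\[
\frac{e^{-(y_1-y_2)^2/2\sigma^2t}}{\sqrt{2\pi\sigma^2t}}\Big(1-e^{-2y_1y_2/\sigma^2t}\Big)=(1+o(1))\frac{\sqrt{2/\pi}}{\sigma^3n^{3/2}}\,y_1y_2 .
\]
We need it with $y_1=y+O(d)$, integrated over a window of length $(2+o(1))d$ in which $y_2=y'+O(d)$. After division by $2d$, the product $y_1y_2$ is thus replaced by a quantity between $(y\mp Cd)_+(y'\mp Cd)_+$.

Up to a negligible error, the two ends are independent with laws $Q^+$ and $Q^-$. By Lemma 4.1,
\[
Q^+[\Xi_m(y\mp Cd)_+]=h_m+O(dp_m)=h(\Xi)+o(\bar H),
\]
and the same holds at the other end. \fin

\stm{Corollary 4.3} For $x,x'\ge1$ and $r\in\R$,
\[
Q_n\big[\Xi_m^x\,I(n^{1/3})\,\hat\Xi^{x'}_m;\ \xi\in[r,r+1]\big]\le C(x+x'+|r|)^8n^{-3/2}.
\]
The same bound holds for the probability that $\xi\in[r,r+1]$, $V_j\le x+j^\alpha$ for $j<n$, and $V_{n-j}-V_n\le x'+j^\alpha$ for $j\le m$.

\prf Both bounds are trivial if $x+x'+|r|\ge n^{1/5}$ or if $n$ is bounded. Otherwise the first follows from Lemma 4.2, and its integrand is bounded below by a positive constant on the event in the second. \fin

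\section{The upper bound}

We now return to the original environment. Write
\[
z_y=e^{\lambda_n}Z_n(y)=e^{-m^\beta(n)}W_n(y),\qquad N_n=\|z\|_1=\sum_yz_y .
\]
For $x\ge1$, put $b_j=x+j^\alpha$ if $j\le n/2$, and $b_j=x-\lambda_n+(n-j)^\alpha$ if $j>n/2$. Let $\mathcal E_x$ be the event that $\log Z_j(y)\le b_j$ for all $j\le n$ and all $y$.

\stm{Lemma 5.1} For all $n\ge1$, $x\ge1$ and $r\in\R$,
\[
\PP(\mathcal E_x^c)\le Cx^8e^{-\theta x},\qquad\E\big[\#\{y:\log z_y\in[r,r+1]\};\,\mathcal E_x\big]\le C(x+|r|)^8e^{-\theta r}.
\]

\prf Consider the first time at which the constraint fails. By \eqref{spine},
\[
\PP(\mathcal E_x^c)\le\sum_{j=1}^n\Pi_j\big[e^{-\theta V_j};\ V_i\le b_i\text{ for }i<j,\ V_j>b_j\big].
\]
Each term is at most $Ce^{-\theta b_j}$. This suffices for $j\le3n/4$, and for bounded $n$. In the other terms, $V_i\le x+i^\alpha$ for $i<j$, and $V_{j-i}-V_j\le i^\alpha$ for $i\le j^{0.99}$. By Corollary 4.3 at time $j$, the part with $V_j-b_j\in[k,k+1]$ is at most
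\[
C\big(x+(n-j)^\alpha+k\big)^8e^{-\theta(x+(n-j)^\alpha+k)},
\]
because $e^{\theta\lambda_n}=n^{3/2}$. Summing over $k\ge0$ and $j$ gives the first bound.

The second expectation equals $\Pi_n[e^{-\theta V_n};\ \xi\in[r,r+1],\ \mathcal E_x]$. Corollary 4.3 applies to it with $x'=x+|r|$. \fin

On $\mathcal E_x$ we have $\log z_y\le x$ for all $y$. Summing over $r$ gives $\E[N_n;\mathcal E_x]\le Cx^8e^{(1-\theta)x}$, and hence $\PP(N_n>e^x)\le Cx^8e^{-\theta x}$. Thus $\E N_n^\delta\le C$. Since $n/(n-i)\le i+1$ for $i<n$, it follows that
\begin{equation}\label{moment}
\E\big(e^{\lambda_n}Z_{n-i}\big)^\delta\le C(1+i)^C\qquad(0\le i\le n).
\end{equation}
Lemma 5.1 also shows that for $\gamma>\theta$
\begin{equation}\label{small}
\sum_yz_y^\gamma\,\one\{z_y\le\varepsilon\}\to0\quad\text{in probability as }\varepsilon\to0,\text{ uniformly in }n.
\end{equation}

\section{Convergence under the gap condition}

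Let $\mathcal G$ be the class of $C^1$ functions $g$ on $[0,\infty)$ such that $g(0)=0$, $g'$ lies between two positive constants, and $r\mapsto g'(e^r)$ is Lipschitz. Write $g[z]=\sum_yg(z_y)$ and $g_s(\cdot)=g(s\,\cdot)$. Unless stated otherwise, constants may now depend on $g$. Put
\[
\bM=e^{\lambda_n}\bP_n=a_nn^{3/2}e^{(1-\theta)\xi}\,Q_n .
\]
For a function $F$ of the environment, \eqref{spine} gives
\begin{equation}\label{palm}
\E\Big[F\sum_yz_yg'(z_y)\,e^{-g[z]}\Big]=\bM\big[Fg'(e^\xi)e^{-g[z]}\big].
\end{equation}

The cluster at the tip of the spine is the part $z^R$ of $z$ that comes from the terms $i\ge n-m$ in \eqref{last}:
\[
z^R_y=e^\xi\sum_{j=0}^me^{V_{n-j}-V_n}Y_{n-j}(y).
\]
We can thus define a function $\Theta^x_m(r)$ of the last $m$ coordinates $\zeta_t$ by
\[
\Theta_m^x(\xi)=e^{-g[z^R]}\,\hat\Xi_m^{x-\xi}=e^{-\Psi},\qquad\Psi=g[z^R]+\sum_{j=0}^me^{V_{n-j}+\lambda_n-x-2j^\alpha}.
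\]
For fixed $x\ge1$, $\Theta^x(r)$ is a backward barrier at level zero, with constants locally uniform in $r$. For $r<0$ it is also a barrier at level $-r$, with constants uniform in $r$. Indeed, by the last bound in Lemma 2.2, the last $m^2+1$ variables $Y_i$ are at most $e^{m^{1/5}}$ except with probability $O(m^{-A})$, which gives \eqref{barrier}. The Lipschitz property holds because changing all $U_j$ by at most $\varepsilon\le1$ changes $\Psi$ by at most $C\varepsilon\Psi$. The proof of \eqref{linear} shows that $h(\Theta^x(r))\sim|r|$ as $r\to-\infty$.

Define
\[
c_x(g)=a_\infty\frac{\sqrt{2/\pi}}{\sigma^3}\int_\R e^{(1-\theta)r}g'(e^r)\,h(\Theta^x(r))\,dr>0 .
\]
Let $\Xi$ be a forward barrier bounded by a constant times some $\Xi^{x'}$, and let $-2n^{1/3}\le b\le n^{1/3}$. Then
\begin{equation}\label{master}
\bM\big[\Xi_m\,I(b)\,g'(e^\xi)\,\Theta^x_m(\xi)\big]\longrightarrow h(\Xi)\,c_x(g)<\infty ,
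\end{equation}
uniformly over such barriers with common constants, $m_0$ and $x'$. To see this, sum Lemma 4.2 over unit intervals. The tails of the sum are controlled by Corollary 4.3, since $\Theta^x(r)\le e^{-ce^r}\hat\Xi^{x+|r|}$ and $\theta<1$.

The number $c_x(g)$ increases to a limit $c(g)$ as $x\to\infty$. Translating $r$ gives $c_x(g_s)=s^\theta c_{x+\log s}(g)$, so
\begin{equation}\label{scaling}
c(g_s)=s^\theta c(g).
\end{equation}

We first show that the spine may be assumed to stay low.

\stm{Lemma 6.1} Let $\Lambda=e^{-g[z]}\bM$. Its total mass is bounded, and
\[
\lim_{x\to\infty}\limsup_{n\to\infty}\Lambda\big[1-\hat\Xi_m^{x-\xi}\big]=0,\qquad\lim_{k\to\infty}\limsup_{n\to\infty}\Lambda\big[1-A^k_mI(-n^{1/3})\big]=0 .
\]

\prf For an event $\mathcal E$ of the environment, $\Lambda(\mathcal E)=\E[N_ne^{-g[z]};\mathcal E]\le C\PP(\mathcal E)$. On $\mathcal E_{x/2}$ and for large $n$, we have $\Xi_m^xI(n^{1/3})\hat\Xi_m^{x-\xi}\ge1-Ce^{-x/2}$. By Lemma 5.1, inserting this product therefore costs $o(1)$ as $x\to\infty$. This proves the first limit.

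Insert the product in the second expression and use $g[z]\ge g[z^R]$. By \eqref{master}, the upper limit in $n$ is then at most $Cc_x(g)\big(h(\Xi^x)-h(\Xi^xA^k)\big)$. For fixed $x$, the sequences $\Xi^xA^k$ are barriers at level zero, with constants and $m_0$ independent of $k$. At the index $\lfloor k\rfloor$ they differ from $\Xi^x$ only if $\max_{j\le k}V_j>k-k^\alpha$, which has probability $O(k^{-A})$. By Lemma 4.1, $h(\Xi^x)-h(\Xi^xA^k)\to0$ as $k\to\infty$. \fin

For $k,x\ge1$ we now put
\[
\chi=A_m^k\,I(-n^{1/3})\,e^{-\Psi},\qquad\mu=g'(e^\xi)\,\chi\,\bM .
\]
The function $\chi$ is decreasing in the environment. Where it is positive, $V_i\le k-i^\alpha$ for all $i<n-m$. The mass of $\mu$ tends to $h(A^k)c_x(g)$, and $\mu\le Cn^{3/2}Q_n$.

\stm{Lemma 6.2} With $C$ independent of $g,k,x$ and $n$,
\begin{equation}\label{rest}
\bM\big[\chi\,\|z-z^R\|_1^\delta\big]\le Ce^{\delta k}\,\bM[\chi].
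\end{equation}
Moreover, $c(g)<\infty$ and $\liminf_n\E[N_ne^{-N_n}]>0$.

\prf Where $\chi>0$, we have $\|z-z^R\|_1^\delta\le\sum_ie^{\delta(k-i^\alpha)}(e^{\lambda_n}Y_i)^\delta$. Now \eqref{harris}, \eqref{off} and \eqref{moment} give \eqref{rest}. By Markov's inequality,
\[
C\ge\E[N_ne^{-g[z]}]\ge\bM\big[\chi e^{-C\|z-z^R\|_1}\big]\ge c_k\bM[\chi],
\]
where $c_k>0$ does not depend on $x$ or $n$. By \eqref{linear} we can choose $k$ with $h(A^k)>0$. Letting $n\to\infty$ bounds $c_x(g)$ uniformly in $x$. Taking $g(z)=z$ gives the last claim. \fin

Let $\mathcal F_l$ be generated by the environment up to time $l$, and let $L_{l,n}(g)=\E[e^{-g[z]}\mid\mathcal F_l]$. The next lemma replaces the branching property. It says that removing the cluster at the tip leaves an ordinary partition function.

\stm{Lemma 6.3} For fixed $g,k,x$,
\[
\lim_{l\to\infty}\limsup_{n\to\infty}\ \sup_F\Big|\mu\big[Fe^{-(g[z]-g[z^R])}\big]-\mu\big[FL_{l,n}(g)\big]\Big|=0,
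\]
where $F$ ranges over the $\mathcal F_l$-measurable functions with values in $[0,1]$.

\prf In this proof constants may depend on $k$ and $x$, and $o(1)$ refers to the limit in the statement. Use the word metric given by the support of $\nu$ and its inverses, and consider the tube
\[
\mathcal T=\{(t,y):l<t\le n,\ \mathrm{dist}(y,S_t)\le\varepsilon_0t\},
\]
where $\varepsilon_0\in(0,1)$ is a small constant. Let $z^o$ be the part of $z$ that comes from paths avoiding $\mathcal T$. Let $L^o$ be the average of $e^{-g[z^o]}$ over the variables outside $\mathcal T$ after time $l$.

\emph{Paths that enter the tube.} A path counted in $z-z^R-z^o$ visits $\mathcal T$, and its last contact with the spine is at a time $i<n-m$. We bound the $\delta$th moment of these paths under $\chi\bM$ as in \eqref{rest}. The times $i>l/2$ contribute at most $C\sum_{i>l/2}e^{-\delta i^\alpha}i^C$. For $i\le l/2$, sum in addition over a visited point $(t,y)\in\mathcal T$. There are at most $e^{C\varepsilon_0t}$ choices of $y$, and $t-i\ge t/2$. By \eqref{two}, $u<0$ and \eqref{moment}, these paths contribute at most
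\[
C\sum_{t>l}e^{C\varepsilon_0t}e^{-ct}t^C,
\]
which is $o(1)$ if $\varepsilon_0$ is small. The vector $z^R$ is supported within distance $2m\le\varepsilon_0n$ of $S_n$, where $z^o$ vanishes. Hence $g[z]-g[z^R]-g[z^o]\to0$ in $\mu$-measure.

Next replace the whole environment after time $l$ by a fresh centered one, keeping $\mathcal T$ fixed. The averages of $e^{-g[z]}$ and $e^{-g[z^o]}$ over the fresh variables are $L_{l,n}(g)$ and $L^o$. Decompose a path that visits $\mathcal T$ at its last contact with the spine up to time $l$. The same two bounds apply, and give $\mu[|L_{l,n}(g)-L^o|]=o(1)$. It remains to compare $\mu[Fe^{-g[z^o]}]$ with $\mu[FL^o]$.

\emph{Resampling outside the tube.} Let a star indicate that the variables outside $\mathcal T$ after time $l$ have been resampled independently. Put $\psi=g'(e^\xi)\chi$. Given the spine and the variables that are not resampled, $\psi^*$ is independent of $z^o$ and has the law of $\psi$. Therefore
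\[
\bM\big[F\psi^*e^{-g[z^o]}\big]=\bM[F\psi L^o]=\mu[FL^o],
\]
and it suffices to prove $\bM[|\psi-\psi^*|]=o(1)$.

Call a pair $(i,j)$ long if $j>l$ and $j-i\ge\varepsilon_0j/3$. An excursion from $i$ to $j$ through a resampled site $(t,y)$ satisfies $\varepsilon_0t<\mathrm{dist}(y,S_t)\le2(j-t)$, so $(i,j)$ is long. Decomposing a path according to its long excursions gives
\begin{equation}\label{resample}
V^*_t\le V_t+\Sigma\quad\text{for all }t,\qquad\Sigma=\sum_{(i,j)\text{ long}}E^*_{i,j}/Z_{i,j}.
\end{equation}
Also $V^*_t=V_t$ for $t\le l$.

Let $\mathcal B$ be the event that
\begin{itemize}
\item[(i)] $Z_{i,j-1}\ge e^{u(j-1-i)}$ for all long pairs $(i,j)$;
\item[(ii)] $V_j\le k-2j^\alpha$ for $l<j\le m$, and $I(-2n^{1/3})=1$.
\end{itemize}
By Lemma 2.2, the failure of (i) for some $j>m$ is negligible, also under $\mu$. Multiplying $A^k_m$ by the indicator of the conditions with $j\le m$ defines a forward barrier. By Lemma 2.2 again, its constants do not depend on $l$, and it equals $A^k$ at the index $l$. Thus \eqref{master} and Lemma 4.1 give $\limsup_n\mu(\mathcal B^c)\le Cl^{-0.08}$.

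On $\mathcal B$, each term of $\Sigma$ is at most $C(E^\circ_{i,j})^*e^{-u(j-i)}$. By \eqref{harris} and \eqref{off},
\[
\bM[\chi\Sigma^\delta;\mathcal B]\le C\sum_{(i,j)\text{ long}}e^{-c(j-i)}=o(1).
\]
So $\Sigma\to0$ in $\mu$-measure. On $\mathcal B\cap\{\Sigma\le\varepsilon\}$ with $\varepsilon\le1$, \eqref{resample} and (ii) show that the two indicators in $\chi^*$ equal one. The variables $Y_i(y)$ with $i\ge n-m$ are not affected by the resampling, so $\Psi^*\le(1+C\varepsilon)\Psi$. On this event, therefore,
\[
(\chi-\chi^*)_+\le C\varepsilon\,A_m^kI(-n^{1/3})\,e^{-\Psi/2}.
\]
The $\bM$-integral of the right side is at most $C\varepsilon$, by \eqref{master} for $g/2$ and $x+\log2$. The two environments are exchangeable under $\bM$, so $\bM[|\chi-\chi^*|]=2\bM[(\chi-\chi^*)_+]=o(1)$. Using exchangeability and \eqref{resample} once more,
\[
\bM\big[\min(\chi,\chi^*)\min(1,|\xi-\xi^*|)\big]\le2\bM[\chi\min(1,\Sigma)]=o(1).
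\]
Since $g'(e^r)$ is bounded and Lipschitz in $r$, these two bounds give $\bM[|\psi-\psi^*|]=o(1)$. \fin

We can now construct $D$, the analogue of the limit of the derivative martingale. If $F$ is $\mathcal F_l$-measurable with values in $[0,1]$, then $FA^k$ is a forward barrier. The convergence in Lemma 4.1 is uniform in $F$, so $F\mapsto h(FA^k)$ is a finite measure on $\mathcal F_l$. It is absolutely continuous with respect to $\PP$, because $Q^+\le C\Pi_l$ on the first $l$ coordinates. Define $D_{k,l}$ by
\[
h(FA^k)=\E[FD_{k,l}].
\]
This is a nonnegative martingale in $l$ with mean $h(A^k)$, and it increases with $k$. Let
\[
D=\lim_{k\to\infty}\lim_{l\to\infty}D_{k,l}\in[0,\infty].
\]

\stm{Lemma 6.4} Almost surely $0<D<\infty$. For every $g\in\mathcal G$,
\[
\lim_{l\to\infty}\limsup_{n\to\infty}\E\big|L_{l,n}(g)-e^{-c(g)D/\theta}\big|=0 .
\]

\prf Let $L(s)=L_{l,n}(g_s)$ and let $F$ be as in Lemma 6.3. The left side of \eqref{palm} for $g_s$ equals $-\E[FsL'(s)]$. By Lemmas 6.1 and 6.3, the right side may be replaced by $\mu[FL(s)]$, with $\mu$ formed from $g_s$. By \eqref{master} for the barrier $FL(s)A^k$, this is $c_x(g_s)\E[FL(s)D_{k,l}]+o(1)$. All errors are uniform in $F$. Since $\E D_{k,l}$ does not depend on $l$, we may let $x\to\infty$ at fixed $k$. With \eqref{scaling} we obtain
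\[
\lim_{k\to\infty}\limsup_{l\to\infty}\limsup_{n\to\infty}\ \E\big|sL'(s)+c(g)s^\theta D_{k,l}L(s)\big|=0 .
\]
For $s\in[s_0,1]$, the expectation is at most $C+c(g)h(A^k)$. After the two inner limits it is bounded independently of $k$, because the mass of $\Lambda$ is bounded. By Fatou's lemma the same limit therefore holds for its integral over $[s_0,1]$. Solving the linear differential equation gives
\[
\lim_{l\to\infty}\limsup_{n\to\infty}\E\big|L(1)-L(s_0)\,e^{-c(g)(1-s_0^\theta)D/\theta}\big|=0 .
\]
By \eqref{moment}, $\E[1-L(s_0)]\le Cs_0^\delta$. Letting $s_0\to0$ proves the convergence. Applying it to $g_s$ and letting $s\to0$ shows that $D<\infty$.

By the last claim of Lemma 6.2, $\PP(D>0)>0$. Adding $r$ to one variable $\omega(t,y)$ preserves null sets and changes $N_n$ by a factor at most $e^{\beta|r|}$. The convergence for $g(z)=sz$ shows that it changes $D$ by a factor at most $e^{\theta\beta|r|}$, almost surely. Hence $\{D=0\}$ is independent of every finite set of coordinates. It is trivial, and so $D>0$ almost surely. \fin

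\stm{Theorem 6.5} Suppose that the gap condition \eqref{gap} holds, and let $m^\beta(n)=vn-\frac3{2\theta}\log n$. There are real constants $x_\gamma$, $\gamma\in(\theta,\infty]$, such that:
\begin{itemize}
\item[(a)] $e^{-m^\beta(n)}W_n$ converges in law, jointly with $\omega$, to $e^{x_1}D^{1/\theta}\mathcal S$, where $\mathcal S$ is independent of $\omega$ and $\E e^{-s\mathcal S}=e^{-s^\theta}$;
\item[(b)] for each $\gamma\in(\theta,\infty]$, $G_n^\gamma(x+m^\beta(n)+x_\gamma)$ converges uniformly to $w(x)=\E\exp(-e^{-\theta x}D)$;
\item[(c)] $1-w(x)\sim xe^{-\theta x}$ as $x\to\infty$.
\end{itemize}

\prf (a) Lemma 6.4 and \eqref{scaling} show that for every bounded function $F$ of the environment and every $g\in\mathcal G$,
\begin{equation}\label{laplace}
\E\big[Fe^{-g[sz]}\big]\to\E\big[Fe^{-c(g)s^\theta D/\theta}\big].
\end{equation}
Take $g=\mathrm{id}$ and $e^{\theta x_1}=c(\mathrm{id})/\theta$.

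(b) By (a), $\log N_n$ is tight. Together with \eqref{small}, this shows that $\log\|z\|_\gamma$ is tight for every $\gamma\in(\theta,\infty]$. Let $\gamma<\infty$. Choose $g^\varepsilon\in\mathcal G$ equal to $z^\gamma$ on $[\varepsilon,1/\varepsilon]$ and at most $z^{\min(\gamma,1)}$ on $[0,\varepsilon]$. For each $s$, \eqref{small} gives $g^\varepsilon[sz]-\|sz\|_\gamma^\gamma\to0$ in probability as $\varepsilon\to0$, uniformly in $n$. By \eqref{laplace}, $c(g^\varepsilon)/\theta$ has a limit. By tightness this limit lies in $(0,\infty)$, and we call it $e^{\theta x_\gamma}$. Taking $s=e^{-x-x_\gamma}$ proves pointwise convergence.

For $\gamma=\infty$, note that $G^\gamma_n(\,\cdot+m^\beta(n))$ is the distribution function of $\log\|z\|_\gamma$ plus $\gamma^{-1}$ times an independent standard Gumbel variable. For $\gamma\ge1$,
\[
\|z\|_\infty\le\|z\|_\gamma\le\|z\|_\infty^{1-1/\gamma}N_n^{1/\gamma}.
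\]
So as $\gamma\to\infty$ this sum approaches $\log\|z\|_\infty$ in probability, uniformly in $n$. Hence $x_\gamma$ has a finite limit $x_\infty$, and the convergence holds for $\gamma=\infty$. It is uniform in $x$ in all cases, since $w$ is a continuous distribution function.

(c) Let $s=e^{-r}$ with $r$ large, take $g(z)=sz$, and write $c_1=c(\mathrm{id})$. By (a),
\[
\lim_n\E[sN_ne^{-sN_n}]=c_1s^\theta\,\E\big[De^{-c_1s^\theta D/\theta}\big].
\]
With $k=r-\sqrt r$, \eqref{palm} and \eqref{rest} give
\[
\E[sN_ne^{-sN_n}]\ge s\bM\big[\chi\big(1-(s\|z-z^R\|_1)^\delta\big)\big]\ge\big(1-Ce^{-\delta\sqrt r}\big)\,s\bM[\chi].
\]
Letting $n\to\infty$ and then $x\to\infty$, the factor $s\bM[\chi]$ tends to $h(A^k)c_1s^\theta$.

For the upper bound, Lemma 5.1 gives $\PP(\mathcal E_{r+\sqrt r}^c)=o(s^\theta)$. On $\mathcal E_{r+\sqrt r}$ and for large $n$, we have $\Xi_m^{r+2\sqrt r}I(n^{1/3})\ge1-Ce^{-\sqrt r}$. Insert this factor in \eqref{palm}, and insert $\hat\Xi_m^{x-\xi}$ by Lemma 6.1. Then \eqref{master} bounds the limit by
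\[
o(s^\theta)+(1+o(1))\,h(\Xi^{r+2\sqrt r})\,c_1s^\theta\qquad(r\to\infty).
\]
By \eqref{linear}, both bounds are asymptotic to $rc_1s^\theta$. Thus $\E[De^{-tD}]\sim\theta^{-1}\log(1/t)$ as $t\to0$. Integrating over $0<t<e^{-\theta x}$ proves (c). \fin

\section{Verifying the gap condition}

We now let $\beta$ vary and write $\phi_\beta$ for $\phi$.

\stm{Lemma 7.1} If \eqref{gap} holds, then $\theta$ is the only minimizer of $\phi(q)/q$ in $(0,1]$.

\prf Otherwise $\phi(q)=qv$ on an interval containing $\theta$. At an interior point $q\ne\theta$ of this interval, $\phi'(q)=v\ge\phi'(\theta-)>v_0$. So Lemma 2.2 applies with $q$ in place of $\theta$, and $Q_n[e^{(q-\theta)V_n}]=a_n(q)/a_n$ is bounded. This contradicts Lemma 3.4, since $\sigma>0$. \fin

\stm{Theorem 7.2} For every $\nu$ satisfying \eqref{rho}, we have $0<\beta_c<\infty$. There is a $\beta_1>\beta_c$ such that the gap condition, and hence the conclusion of Theorem 6.5, holds for all $\beta\in(\beta_c,\beta_1)$.

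\prf Gaussian integration by parts gives $\partial_\beta\E W_n(y)^q=-\beta q(1-q)\E[W_n(y)^qO]$. Here $O\in[0,n]$ is the mean number of meetings of two independent paths sampled from $W_n(y)$. Hence
\begin{equation}\label{lip}
0\le\phi_\beta(q)-\phi_{\beta'}(q)\le\tfrac12q(1-q)(\beta'^2-\beta^2)\qquad(\beta\le\beta').
\end{equation}
Comparison with $\beta=0$ and submultiplicativity give
\[
(1-q)\log\frac1\rho\ \le\ \phi_\beta(q)+\tfrac12q(1-q)\beta^2\ \le\ \log\sum_y\nu(y)^q .
\]
Since $\phi_\beta(1)=0$, it follows that $\phi'_\beta(1-)$ is continuous and nondecreasing in $\beta$, is negative at $\beta=0$, and tends to infinity. Let $\beta_*$ be its largest zero. The lower bound also shows that $\phi_\beta(q)/q\to\infty$ as $q\to0$, locally uniformly in $\beta$. Thus for $\beta>\beta_*$ we have $v<0$, and the infimum is attained at some $\theta(\beta)\in(0,1)$.

At $\beta_*$ we have $v=0$. If $\phi_{\beta_*}$ vanished at some $q<1$, it would vanish on $[q,1]$. Since $v_0\le\log\rho<0$, the gap condition would hold at every point of $(q,1)$, contrary to Lemma 7.1. Therefore $\phi_{\beta_*}>0$ on $(0,1)$. By \eqref{lip}, $\theta(\beta)\to1$ and $v\to0$ as $\beta\downarrow\beta_*$. For fixed $q<1$, convexity then gives
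\[
\liminf_{\beta\downarrow\beta_*}\phi'_\beta(\theta(\beta)-)\ge-\frac{\phi_{\beta_*}(q)}{1-q}.
\]
The right side tends to $0>\log\rho$ as $q\to1$. By \eqref{v0}, the gap condition holds on an interval $(\beta_*,\beta_1)$.

Finally, $f\le v$ by Jensen's inequality, so $f<0$ above $\beta_*$. On $(\beta_*,\beta_1)$, Theorem 6.5 and Gaussian concentration give $f=v$. Integration by parts as above shows that $f$ is continuous and nonincreasing. Hence $f(\beta_*)=0$ and $\beta_*=\beta_c$. \fin

\stm{Theorem 7.3} For every $\varepsilon\in(0,1)$ there is a $K_0$ with the following property. If $\nu$ is uniform on a symmetric set of $K\ge K_0$ elements and $\rho\le K^{-\varepsilon}$, then the gap condition holds for all $\beta>\beta_c$.

\prf Put $\beta_K=\sqrt{2\log K}$ and $b_0=\sqrt{1-\varepsilon}$. Here $o(1)$ refers to $K\to\infty$, uniformly in $\beta$ and in the group. We shall use $\|\nu_j\|_2^2\le\rho^{2j-2}/K$.

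We first show that $\beta_c\ge(1-o(1))\beta_K$. Let $\beta=b\beta_K$ with $b<1$, and choose $s\in(0,1)$ with $b^2(1+s)<1$. Use the spine of Section 2 without the factors $e^{-v}$, so that $\sum_y\E W_n(y)^{1+s}=\bP_n[Z_{0,n}^s]$. Decomposing at the contacts with the spine writes $Z_{0,n}$ as a sum of products of independent variables $E_{i,j}$. By Jensen's inequality,
\[
\sum_{j\ge1}\bP_j[E_{0,j}^s]\le e^{\beta^2s(1+s)/2}\sum_{j\ge1}\|\nu_j\|_2^{2s}\le\frac{K^{s(b^2(1+s)-1)}}{1-\rho^{2s}}<1
\]
for large $K$. So $\sum_y\E W_n(y)^{1+s}\le1$. Convexity in the exponent gives $\phi_\beta\ge0$ on $(0,1]$, and hence $\beta\le\beta_c$.

Now let $\beta>\beta_c$, and let $\theta\in(0,1)$ be a minimizer in \eqref{phi}. We remove the normalization by setting
\[
\tilde W_n(y)=(Ke^{\beta^2/2})^nW_n(y),\qquad\Phi(t)=\lim_n\frac1n\log\sum_y\E\tilde W_n(y)^{t/\beta}\quad(0<t\le\beta).
\]
Then $\Phi(t)/t$ attains its minimum $\tilde v$ at $t_*=\beta\theta$. The gap condition reads
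\[
\Phi'(t_*-)>\tilde v_0:=\limsup_n(\beta n)^{-1}\max_y\E\log\tilde W_n(y).
\]
Summing over paths gives $\Phi(t)\le(\beta_K^2+t^2)/2$. Taking $t=\min(\beta,\beta_K)$, we get $\tilde v\le(1+o(1))\beta_K$. Let $t_0=b_0\beta_K$, which is less than $\beta$ for large $K$. At most $(K\rho)^n\le e^{nt_0^2/2}$ paths end at a given $y$. So $\E\tilde W_n(y)^{t_0/\beta}\le e^{nt_0^2}$, and $\tilde v_0\le t_0$.

For a lower bound on $\Phi$, fix $b\in(b_0,1)$ so close to one that $b(b-b_0)>(1-b_0^2)/2$. Call a site open if $\omega\ge b\beta_K$ there. This has probability $p=K^{-b^2+o(1)}$, so $Kp\rho^2\le1$ for large $K$. Let $\mathcal N(y)$ be the number of open paths of length $n$ that end at $y$. Then $\sum_y\E\mathcal N(y)=(Kp)^n$. Cut a pair of paths with a common endpoint at its meeting times. A piece of length $j$ contributes at most
\[
K^{2j}\|\nu_j\|_2^2\,p^{2j-1}\le(Kp)^j(Kp\rho^2)^{j-1}\le(Kp)^j .
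\]
Thus $\sum_y\E\mathcal N(y)^2\le(2Kp)^n$. By the Cauchy--Schwarz inequality, the expected number of $y$ with $\mathcal N(y)>0$ is at least $(Kp/2)^n$. Therefore
\[
\Phi(t)\ge\tfrac12(1-b^2-o(1))\beta_K^2+b\beta_Kt .
\]
At $t=t_*$ this gives $\tilde v\ge b\beta_K$ and $t_*\ge(\frac{1+b}2-o(1))\beta_K\ge b\beta_K$. Consequently
\begin{align*}
\Phi(t_*)-\Phi(t_0)-t_0(t_*-t_0)&\ge t_*(\tilde v-t_0)-\tfrac12(\beta_K^2-t_0^2)\\
&\ge\big(b(b-b_0)-\tfrac12(1-b_0^2)\big)\beta_K^2>0 .
\end{align*}
By convexity, $\Phi'(t_*-)>t_0\ge\tilde v_0$. \fin

\stm{Corollary 7.4} Every finitely generated nonamenable group has a Cayley graph on which the conclusion of Theorem 6.5 holds for simple random walk at every $\beta>\beta_c$. The same is true on every regular tree of sufficiently large degree.

\prf Thom \cite[Corollary 6]{Thom} proved that for every nonamenable group there is an $\varepsilon>0$ such that arbitrarily large finite symmetric subsets $A$ have $\rho<|A|^{-\varepsilon}$ for the uniform measure on $A$. Adjoining a fixed finite symmetric generating set adds a bounded amount to $|A|$ and to the norm of convolution by $\one_A$. So Theorem 7.3 applies with $\varepsilon/2$. The $K$-regular tree is a Cayley graph with $\rho=2\sqrt{K-1}/K$, so it applies there too. \fin

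\section{Concluding remarks}

The factor $\frac32$, the stable limit and the tail $xe^{-\theta x}$ do not require that separated paths stay apart. It is enough that the paths which carry the partition function collect free energy faster than a polymer with a prescribed endpoint can. Apart from translation invariance, the only geometric fact used in Sections 2--6 is that balls grow at most exponentially. On $\Z^d$ the number of endpoints is polynomial, so $v\le v_0$ and the gap condition fails.

On the Derrida--Spohn tree, $\beta$ and $\gamma$ enter essentially through their product, so freezing in $\gamma$ is also freezing in $\beta$. On a general Cayley graph, changing $\beta$ also changes the local fluctuations of the polymer around the spine. We do not claim that $\beta\theta$ or the rescaled wave is independent of $\beta$.

The main question left open is whether the gap condition holds for all $\beta>\beta_c$ on every nonamenable Cayley graph. It would follow from the inequality $v_0<v$ together with differentiability of $\phi$ at $\theta$. That inequality is a disordered version of Kesten's theorem, and it resembles the inequality $p_c<p_u$ for percolation. The latter was obtained for a suitable Cayley graph of each nonamenable group in \cite{PSN,Thom}, and for all of them only in the recent preprint \cite{OAI}. Any further case of the gap condition would extend Theorem 6.5 with no change to its proof.

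\begin{thebibliography}{99}

\bibitem{Aidekon} E. A\"id\'ekon. Convergence in law of the minimum of a branching random walk. \emph{Ann. Probab.} 41 (2013), 1362--1426.

\bibitem{Birkner} M. Birkner. A condition for weak disorder for directed polymers in random environment. \emph{Electron. Commun. Probab.} 9 (2004), 22--25.

\bibitem{Bramson} M. Bramson. Convergence of solutions of the Kolmogorov equation to travelling waves. \emph{Mem. Amer. Math. Soc.} 44 (1983), no. 285.

\bibitem{CIV} M. Campanino, D. Ioffe and Y. Velenik. Ornstein--Zernike theory for finite range Ising models above $T_c$. \emph{Probab. Theory Related Fields} 125 (2003), 305--349.

\bibitem{CLD} D. Carpentier and P. Le Doussal. Glass transition of a particle in a random potential, front selection in nonlinear renormalization group, and entropic phenomena in Liouville and sinh-Gordon models. \emph{Phys. Rev. E} 63 (2001), 026110.

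\bibitem{CV} F. Comets and V. Vargas. Majorizing multiplicative cascades for directed polymers in random media. \emph{ALEA} 2 (2006), 267--277.

\bibitem{CSZ} C. Cosco, I. Seroussi and O. Zeitouni. Directed polymers on infinite graphs. \emph{Comm. Math. Phys.} 386 (2021), 395--432.

\bibitem{DW} D. Denisov and V. Wachtel. Random walks in cones. \emph{Ann. Probab.} 43 (2015), 992--1044.

\bibitem{DS} B. Derrida and H. Spohn. Polymers on disordered trees, spin glasses, and traveling waves. \emph{J. Stat. Phys.} 51 (1988), 817--840.

\bibitem{DRZ} J. Ding, R. Roy and O. Zeitouni. Convergence of the centered maximum of log-correlated Gaussian fields. \emph{Ann. Probab.} 45 (2017), 3886--3928.

\bibitem{GLP} I. Grama, \'E. Le Page and M. Peign\'e. Conditioned limit theorems for products of random matrices. \emph{Probab. Theory Related Fields} 168 (2017), 601--639.

\bibitem{GMX} I. Grama, S. Mentemeier and H. Xiao. The extremal position of a branching random walk on the general linear group. arXiv:2206.04941.

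\bibitem{HH} P. Hall and C. C. Heyde. \emph{Martingale Limit Theory and Its Application}. Academic Press, 1980.

\bibitem{HS} Y. Hu and Z. Shi. Minimal position and critical martingale convergence in branching random walks, and directed polymers on disordered trees. \emph{Ann. Probab.} 37 (2009), 742--789.

\bibitem{Kesten} H. Kesten. Full Banach mean values on countable groups. \emph{Math. Scand.} 7 (1959), 146--156.

\bibitem{Madaule} T. Madaule. Convergence in law for the branching random walk seen from its tip. \emph{J. Theoret. Probab.} 30 (2017), 27--63.

\bibitem{MRV} T. Madaule, R. Rhodes and V. Vargas. Glassy phase and freezing of log-correlated Gaussian potentials. \emph{Ann. Appl. Probab.} 26 (2016), 643--690.

\bibitem{OAI} OpenAI. Nonuniqueness of percolation on nonamenable quasi-transitive graphs. Preprint, September 2026, github.com/openai/math.

\bibitem{PSN} I. Pak and T. Smirnova-Nagnibeda. On non-uniqueness of percolation on nonamenable Cayley graphs. \emph{C. R. Acad. Sci. Paris S\'er. I} 330 (2000), 495--500.

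\bibitem{Thom} A. Thom. A remark about the spectral radius. \emph{Int. Math. Res. Not.} (2015), 2856--2864; arXiv:1306.1767.

\bibitem{Webb} C. Webb. Exact asymptotics of the freezing transition of a logarithmically correlated random energy model. \emph{J. Stat. Phys.} 145 (2011), 1595--1619.

\end{thebibliography}

\end{document}
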